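\documentclass{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{mathrsfs}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\Arr}{Arr}
\DeclareMathOperator{\val}{val}
\newcommand{\NAE}{\textup{NAE}}

\title{A complexity dichotomy for Ramsey arrowing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A graph $G$ arrows a graph $H$ if every red-blue colouring of the edges of $G$ contains a monochromatic copy of $H$. The complexity of deciding this for a fixed $H$ has been studied since the 1970s, and was known for special families such as 3-connected graphs, paths, and stars. We determine it for every graph $H$: the problem is in P if all components of $H$ are stars, and it is coNP-complete otherwise. The hardness proof adapts the method of canonical functions from the dichotomy of Bodirsky, Madelaine, and Mottet for the logic MMSNP. Arrowing problems need not have an $\omega$-categorical template, and we work instead with finite graphs provided by the girth Ramsey theorem of Reiher and R\"odl.
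\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
For graphs $G$ and $H$, one writes $G\to H$ if every colouring of the edges of $G$ with red and blue has a monochromatic subgraph isomorphic to $H$. For fixed $H$, the \emph{arrowing problem} $\Arr(H)$ asks whether a given graph $G$ satisfies $G\to H$. This problem is always in coNP. If $H$ is the path with two edges it is easy, since $G\not\to H$ exactly when all components of $G$ are paths or even cycles. If $H$ is a triangle, its complement is the NP-complete problem \emph{Monochromatic Triangle}~\cite{GJ}.

The classification of these problems goes back to Burr~\cite{Burr}, who also considered the off-diagonal version, where one graph is forbidden in red and another in blue. He proved coNP-completeness for 3-connected graphs, using the \emph{signal senders} of~\cite{BEL,BNR}. Stars and matchings give tractable problems~\cite{BEL,Burr}. Rutenburg~\cite{Rutenburg} proved hardness for the path with three edges. More recently, Hassan, Hemaspaandra, and Radziszowski~\cite{HHR} classified all pairs of paths, and Hassan~\cite{Hassan} classified the pairs that consist of the two-edge path and a 2-connected graph. To our knowledge, the complexity of $\Arr(H)$ has remained open in general, even for trees and for 2-connected graphs.

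\subsection*{Arrowing and MMSNP}
The logic MMSNP of Feder and Vardi~\cite{FV} describes vertex-colouring problems in which finitely many patterns are forbidden under homomorphisms. Bodirsky, Madelaine, and Mottet~\cite{BMM} proved its complexity dichotomy in three steps. First they make the patterns biconnected, so that solutions can be glued at a vertex. Then they use Ramsey theory to find, inside an arbitrary polymorphism, a \emph{canonical} one, which acts on a finite set of types. Finally they show that the canonical behaviours found in different places agree, by joining these places with paths that are longer than the patterns. Hardness can then be lifted from the finite problem on types.

Edge-colouring problems with patterns forbidden under homomorphisms have been studied along these lines by Barsukov, Mottet, and Perinti~\cite{BMP}; see also~\cite{BFHP}. Arrowing is different, because $H$ is forbidden as a \emph{subgraph}. The colourable graphs need not be closed under inverse homomorphisms, and so need not form a constraint satisfaction problem. With arbitrary coloured subgraphs as patterns one obtains every problem in NP up to polynomial-time equivalence~\cite{KN}. Nevertheless, we show that the three steps have counterparts for a single forbidden graph.

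\subsection*{Results}
A \emph{star} is a graph $K_{1,s}$ with $s\geq0$, and a \emph{star forest} is a disjoint union of stars.

\begin{theorem}\label{thm:main}
Let $H$ be a graph. If $H$ is a star forest, then $\Arr(H)$ is in P. Otherwise, $\Arr(H)$ is coNP-complete.
\end{theorem}

No connectivity assumption is made on $H$. For graphs with a cycle we prove a stronger statement, with a gap between the two cases.

\begin{theorem}\label{thm:cycle}
Every graph $H$ with a cycle has a 2-connected subgraph $O$ such that it is NP-hard to distinguish the graphs $G$ with $G\not\to O$ from the graphs $G$ with $G\to H$.
\end{theorem}

\subsection*{Overview}
Section~\ref{sect:arr} fixes the notation. The proof of Theorem~\ref{thm:cycle} has three parts.
\begin{enumerate}
\item In Section~\ref{sect:nf} we find a subgraph $O$ of $H$ that cannot be created by gluing copies of $H$ along vertices and edges. This replaces biconnectivity.
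\item In Section~\ref{sect:can} we construct graphs with finitely many types of edges, in which every colouring is canonical on some copy of a given pattern. Here the girth Ramsey theorem~\cite{RR,RRS} is used.
\item In Section~\ref{sect:gadgets} we carry a constraint on types along long paths to three distant terminals. We do not control the colour of any individual edge, as a signal sender would. Instead, a counting argument shows that monochromatic terminals of different variables must meet in a common gadget.
\end{enumerate}
Section~\ref{sect:dich} completes this proof, gives the algorithm for star forests, and treats the remaining forests. For those, canonical colourings come from the pigeonhole principle.

\section{Arrowing Problems}\label{sect:arr}
All graphs are finite and simple, and $v(G)$ and $e(G)$ denote the numbers of vertices and edges of $G$. Subgraphs and copies need not be induced. A 2-connected graph has at least three vertices. Unless stated otherwise, a \emph{colouring} is a colouring of the edges with red and blue, and $\bar c$ is the colour different from $c$.

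Deleting the isolated vertices of $H$ does not change $\Arr(H)$ on inputs with at least $v(H)$ vertices. So from now on $H$ is a fixed graph with at least one edge and without isolated vertices, and $n:=v(H)$.

An instance of \emph{not-all-equal satisfiability}, $\NAE$, is a list of triples of variables. It is \emph{satisfiable} if the variables can be given the values red and blue so that no triple is monochromatic. This problem is NP-complete~\cite{Lovasz,Schaefer}. The following refinement is standard.

\begin{lemma}\label{lem:nae}
$\NAE$ remains NP-complete if every triple consists of three distinct variables and every variable lies in at most five triples.
\end{lemma}
\begin{proof}
The seven lines of the Fano plane form an unsatisfiable instance. Six of them are satisfied by giving one value to the points of the seventh line and the other value to the remaining points. Hence six lines force two given points to be equal, and allow both values. Give every occurrence of a variable its own copy, and tie consecutive copies together with this gadget.
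\end{proof}

\section{Normal Forms}\label{sect:nf}
In Sections~\ref{sect:nf} to~\ref{sect:gadgets} we assume that $H$ contains a cycle.

\subsection{Trees of cells}
\begin{definition}\label{def:tree}
A \emph{tree of cells} is a graph $X_1\cup\dots\cup X_k$ together with its subgraphs $X_1,\dots,X_k$, the \emph{cells}, such that for every $j\geq2$ the set
\[z_j:=V(X_j)\cap V(X_1\cup\dots\cup X_{j-1})\]
has at most one element, or is an edge of both $X_j$ and $X_1\cup\dots\cup X_{j-1}$. It is an \emph{$H$-tree} if every cell is isomorphic to a subgraph of $H$.
\end{definition}

Join each cell $X_j$ to an earlier cell that contains $z_j$ (as an edge, if $|z_j|=2$). This gives a tree decomposition in which adjacent cells share at most one vertex, or exactly the ends of a common edge. Listing the cells along this tree, we see that the enumeration in Definition~\ref{def:tree} can start with any cell.

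\begin{lemma}\label{lem:subst}
Suppose that every cell $X_j$ of a tree of cells $Y$ is a subgraph of a tree of cells $Y_j$. Then $Y$ is a subgraph of a tree of cells whose cells are copies of the cells of the $Y_j$. The same holds for coloured graphs.
\end{lemma}
\begin{proof}
Take the vertices of $Y_j$ outside $X_j$ to be new. List the cells of $Y_1,Y_2,\dots$ in turn, starting in $Y_j$ with a cell that contains $z_j$ (as an edge, if $|z_j|=2$).
\end{proof}

\begin{lemma}\label{lem:split}
Let $Z$ be a 2-connected subgraph of a tree of cells. Then $Z$ is a subgraph of a tree of cells $Z_1\cup\dots\cup Z_l$, where each $Z_i$ is a 2-connected subgraph of one of the given cells and $V(Z_i)\subseteq V(Z)$. If $Z$ does not lie in a single cell, then $v(Z_i)<v(Z)$ for all $i$.
\end{lemma}
\begin{proof}
We use induction on the number $k$ of cells, the case $k=1$ being trivial. Let $Y:=X_1\cup\dots\cup X_{k-1}$. If $V(Z)\subseteq V(Y)$ then $Z\subseteq Y$, and we apply the induction hypothesis. If $V(Z)\subseteq V(X_k)$ then $Z\subseteq X_k$, and we are done.

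Otherwise $z_k$ separates $Z$, so it is an edge $xy$ with $x,y\in V(Z)$. The graphs $(Z\cap Y)+xy$ and $(Z\cap X_k)+xy$ are 2-connected and have fewer vertices than $Z$. Apply the induction hypothesis to the first, and append the second as a cell.
\end{proof}

\subsection{The normal form}
\begin{definition}
A 2-connected subgraph $O$ of $H$ is \emph{indecomposable} if in every $H$-tree, every copy of $O$ lies in a single cell.
\end{definition}

This is a version, relative to $H$, of the inseparable graphs used in~\cite{RRS}.

\begin{example}
If $H$ is 3-connected, then $H$ itself is indecomposable. If $H$ consists of two triangles with a common edge, then its only indecomposable subgraphs are the triangles.
\end{example}

\begin{proposition}\label{prop:nf}
There are an indecomposable graph $O$, an independent set $I\subseteq V(H)$, and a partition $E(H)=E_1\cup E_2\cup E_3$ such that every copy of $O$ in $H$ has exactly one vertex in $I$ and an edge in each of $E_1,E_2,E_3$.
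\end{proposition}
\begin{proof}
We first claim that every 2-connected subgraph $Z$ of $H$ is a subgraph of a tree of indecomposable cells. This is trivial if $Z$ is indecomposable. Otherwise, Lemma~\ref{lem:split} embeds $Z$ into a tree whose cells are copies of 2-connected subgraphs of $H$ with fewer vertices than $Z$. The claim follows by induction and Lemma~\ref{lem:subst}.

The graph $H$ is a tree of cells whose cells are its blocks. Hence $H$ is a subgraph of an $H$-tree $Y$ in which every cell is a single edge or is indecomposable. Since $H$ has a cycle, indecomposable graphs exist. Let $O$ be one with the largest number of edges. Every copy of $O$ in $Y$ lies in a cell, and by the choice of $O$ it equals that cell.

Go through the cells of $Y$ in order. If $X_j$ is isomorphic to $O$ and $z_j$ contains no marked vertex, mark one vertex of $X_j$ outside $z_j$ (where $z_1:=\emptyset$). Since $z_j$ lies in an earlier cell, induction shows that every cell has at most one marked vertex. The cells isomorphic to $O$ have exactly one. Let $I$ be the set of marked vertices of $H$.

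Similarly, every cell shares at most one edge with its predecessors, and $O$ has at least three edges. So we can label the edges of $Y$ with $1,2,3$, cell by cell, such that each cell isomorphic to $O$ receives all three labels.
\end{proof}

We fix $O$, $I$, and $E_1,E_2,E_3$ as in Proposition~\ref{prop:nf}. Since $O$ is 2-connected, every copy of $O$ in $H$ has an edge that meets $I$ and an edge that avoids $I$.

\subsection{Tame colourings}
\begin{definition}
A coloured graph is \emph{tame} if each of its 2-connected subgraphs with at most $n$ vertices embeds, with its colours, into a coloured $H$-tree in which no cell contains a monochromatic copy of $O$.
\end{definition}

Subgraphs and disjoint unions of tame graphs are tame. A coloured subgraph of $H$ without a monochromatic $O$ is tame.

\begin{lemma}\label{lem:tame}
Let $G$ be a coloured graph.
\begin{enumerate}
\item If $G$ is tame, then it contains no monochromatic copy of $O$.
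\item If every 2-connected subgraph of $G$ with at most $n$ vertices lies in a tree of cells whose cells are tame subgraphs of $G$, then $G$ is tame.
\end{enumerate}
\end{lemma}
\begin{proof}
The first statement holds because $O$ is indecomposable. For the second, apply Lemma~\ref{lem:split} to such a subgraph. Each $Z_i$ is a 2-connected subgraph of a tame graph and has at most $n$ vertices. So it embeds into a coloured $H$-tree as in the definition. Now apply Lemma~\ref{lem:subst}.
\end{proof}

\section{Canonical Colourings}\label{sect:can}
\subsection{Ramsey theory}
A hypergraph is \emph{linear} if any two hyperedges share at most one vertex. It is \emph{ordered} if its vertex set carries a linear order. A family of copies of a hypergraph is a \emph{forest of copies} if it can be enumerated so that each copy meets the union of the earlier ones in at most one vertex, or in a set that is a hyperedge of both. We use the girth Ramsey theorem of Reiher and R\"odl in its ordered form.

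\begin{theorem}[{\cite[Theorem~1.7]{RR}, \cite[Theorem~3.1]{RRS}}]\label{thm:girth}
Let $P$ be an ordered linear uniform hypergraph and let $r,\ell\in\mathbb N$. Then there are an ordered linear hypergraph $Q$ and a family $\mathscr P$ of order-isomorphic copies of $P$ in $Q$ such that
\begin{enumerate}
\item for every colouring of the hyperedges of $Q$ with $r$ colours, some member of $\mathscr P$ is monochromatic;
\item every subfamily of $\mathscr P$ with at most $\ell$ members is contained in a subfamily of $\mathscr P$ that is a forest of copies.
\end{enumerate}
\end{theorem}

We always take $\ell:=n^2$, and we assume that $Q$ is the union of the members of $\mathscr P$. For graphs, a forest of copies is a tree of cells.

\subsection{Typed graphs}
Fix a finite set of \emph{classes} and a finite set of \emph{types}, where each type comes with a pair of classes, possibly equal. A \emph{typed graph} is a graph in which every vertex has a class and every edge has a type, such that the ends of each edge have the classes prescribed by its type. Copies of typed graphs preserve classes and types. A colouring of a typed graph is \emph{canonical} if the colour of an edge only depends on its type.

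\begin{proposition}\label{prop:can}
For every typed graph $P$ without isolated vertices there is a typed graph $\Gamma$ such that
\begin{enumerate}
\item every colouring of $\Gamma$ is canonical on some copy of $P$;
\item every subgraph of $\Gamma$ with at most $n^2$ edges lies in a tree of cells whose cells are subgraphs of $\Gamma$, each a single edge or a copy of a component of $P$.
\end{enumerate}
\end{proposition}
\begin{proof}
Number the types $1,\dots,k$ and order the classes linearly. Let $\kappa^-(t)\leq\kappa^+(t)$ be the classes of the type $t$. Order $V(P)$ so that the classes are non-decreasing. Enlarge every edge of type $t$ to a set of size $2k$, by adding $2t-2$ new vertices placed before $V(P)$ and $2k-2t$ new vertices placed after $V(P)$. This gives an ordered linear hypergraph $P^*$. Let $Q$ and $\mathscr P$ be given by Theorem~\ref{thm:girth} for $P^*$ and $r=2^k$.

For a hyperedge $h=\{x_1<\dots<x_{2k}\}$ of $Q$ and a type $t$, let $h_t$ be an edge of type $t$ between the vertices
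\[(x_{2t-1},\kappa^-(t))\qquad\text{and}\qquad(x_{2t},\kappa^+(t)).\]
The class of a vertex is its second coordinate. Since $Q$ is linear, the edges $h_t$ are pairwise distinct. Let $\Gamma$ be the graph that they form.

For $P'\in\mathscr P$, let $\gamma(P')$ consist of all edges $h_t$ with $h$ in $P'$. This graph is the disjoint union of a copy of $P$ and of single edges. Each vertex of $P'$ occurs in it with exactly one class.

Given a colouring of $\Gamma$, colour each hyperedge $h$ by the tuple of the colours of $h_1,\dots,h_k$. If $P'$ is monochromatic, then the given colouring is canonical on $\gamma(P')$. This proves (1).

A subgraph as in (2) lies in $\gamma(P_1)\cup\dots\cup\gamma(P_m)$ for some forest of copies $P_1,\dots,P_m$. If $P_j$ meets its predecessors in at most one vertex, then so does $\gamma(P_j)$. If it meets them in a hyperedge $h$, then $\gamma(P_j)$ meets its predecessors exactly in the edges $h_1,\dots,h_k$ and their ends. These edges lie in different components of $\gamma(P_j)$. So the components of the graphs $\gamma(P_j)$ are the cells of a tree of cells.
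\end{proof}

\section{Clauses and Variables}\label{sect:gadgets}
\subsection{The clause gadget}
We use the classes $0$ and $(i,l)$ for $1\leq i\leq3$ and $1\leq l\leq n$, and we put $(i,0):=0$. There are two kinds of types:
\begin{itemize}
\item $s_{i,l}$, for $0\leq l\leq n$, with both ends in the class $(i,l)$;
\item $t_{i,l}$, for $1\leq l\leq n$, with ends in the classes $(i,l-1)$ and $(i,l)$.
\end{itemize}
The types $s_{1,0},s_{2,0},s_{3,0}$ are distinct. Let $P$ be the disjoint union of the following typed copies of $H$.
\begin{itemize}
\item The \emph{central copy} has all vertices in the class $0$, and the edges in $E_i$ have type $s_{i,0}$.
\item For all $i$, all $l\geq1$, and both $l'\in\{l-1,l\}$ there is a \emph{link}. In it, the vertices outside $I$ have the class $(i,l')$, and those in $I$ have the other one of the classes $(i,l-1),(i,l)$. The edges that meet $I$ have type $t_{i,l}$, and all other edges have type $s_{i,l'}$.
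\end{itemize}
The links are typed graphs because $I$ is independent. Every type occurs in $P$.

Let $\Gamma$ be given by Proposition~\ref{prop:can}. Its \emph{terminal} $J_i$ is the graph formed by the edges of type $s_{i,n}$. Its \emph{arm} $A_i$ is the subgraph induced by the classes $(i,1),\dots,(i,n)$. Note that $J_i$ is an induced subgraph of $A_i$.

For colours $c_1,c_2,c_3$, the \emph{standard colouring} of $\Gamma$ gives the colour $c_i$ to all edges of type $s_{i,l}$, and the colour $\bar c_i$ to all edges of type $t_{i,l}$. Its restriction to $A_i$ only depends on $c_i$.

\begin{lemma}\label{lem:clause}
The graph $\Gamma$ has the following properties.
\begin{enumerate}
\item If $c_1,c_2,c_3$ are not all equal, then the standard colouring is tame.
\item Every colouring of $\Gamma$ in which $J_1\cup J_2\cup J_3$ is monochromatic contains a monochromatic copy of $H$.
\end{enumerate}
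\end{lemma}
\begin{proof}
(1) By Proposition~\ref{prop:nf}, every copy of $O$ in the central copy or in a link receives both colours. So the claim follows from Proposition~\ref{prop:can}(2) and Lemma~\ref{lem:tame}(2).

(2) The colouring is canonical on a copy of $P$, so it induces a colouring of the types. Suppose that no link in this copy is monochromatic. Then the colour of $t_{i,l}$ differs from the colours of both $s_{i,l-1}$ and $s_{i,l}$. Hence $s_{i,0}$ has the same colour as $s_{i,n}$. It follows that the central copy is monochromatic.
\end{proof}

\subsection{The variable gadget}
Let $J$ be the disjoint union of five copies of each of $J_1,J_2,J_3$. Let $\hat J\supseteq J$ be the corresponding disjoint union of arms. If $\Lambda$ is a graph with a list of embeddings of $J$, called \emph{slots}, then $\hat\Lambda$ denotes the graph obtained by extending every slot to a copy of $\hat J$, using new vertices each time. The \emph{standard colouring} of $\hat\Lambda$ with value $c$ gives the colour $c$ to the edges of $\Lambda$, and colours every arm $A_i$ as in the standard colouring of $\Gamma$ with $c_i=c$.

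We attach at most one clause gadget to each of the fifteen parts of a slot. The next lemma shows that this suffices, provided that there are many more slots than edges. The idea of decoding a popular colour, with a union bound over all colourings, comes from proofs of the sparse incomparability lemma; see~\cite{FV}.

\begin{lemma}\label{lem:variable}
There are a graph $\Lambda$ with slots $\sigma_1,\dots,\sigma_S$, permutations $\pi_1,\pi_2,\pi_3$ of $\{1,\dots,S\}$, and a map $\val$ from the colourings of $\Lambda$ to $\{\text{red},\text{blue}\}$ such that
\begin{enumerate}
\item both standard colourings of $\hat\Lambda$ are tame;
\item for all colourings $\chi_1,\chi_2,\chi_3$ of $\Lambda$ there is a $j$ such that, for each $i$, all edges of the slot $\sigma_{\pi_i(j)}$ have the colour $\val(\chi_i)$ under $\chi_i$.
\end{enumerate}
\end{lemma}
\begin{proof}
Apply Theorem~\ref{thm:girth} to $J$, ordered arbitrarily, with two colours. This gives a graph $\Lambda_0$ with $s$ slots, one of which is monochromatic in any colouring. Put $\varepsilon:=1/(2s)$ and choose an integer $r>24\,e(\Lambda_0)/\varepsilon^3$. Apply Theorem~\ref{thm:girth} to $\Lambda_0$ with $r$ colours, to obtain a graph $\Lambda_1$ and a family $\mathscr L_1$ of copies of $\Lambda_0$.

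Let $\mathscr L\subseteq\mathscr L_1$ be minimal such that every $r$-colouring of $\Lambda_1$ has a monochromatic member of $\mathscr L$, and let $\Lambda$ be the union of $\mathscr L$. The slots of $\Lambda$ are the slots of the members of $\mathscr L$, so $S=s|\mathscr L|$. The slots of $\Lambda_1$ are defined in the same way from $\mathscr L_1$.

(1) By Lemma~\ref{lem:clause}(1), the standard colourings of the arms are tame, and hence so are those of $\hat J$. A connected subgraph of $\hat\Lambda_0$ with at most $n$ vertices is covered by at most $n^2$ extended slots. The corresponding slots belong to a forest of copies, and the extensions of its members form a tree of cells. So $\hat\Lambda_0$ is tame by Lemma~\ref{lem:tame}(2). The same argument, with the copies of $\hat\Lambda_0$ as cells, shows that $\hat\Lambda_1$ is tame. It contains $\hat\Lambda$ as a subgraph.

(2) We first show that every edge $f$ of $\Lambda$ lies in at least $r$ members of $\mathscr L$. By minimality, there is an $r$-colouring in which no member avoiding $f$ is monochromatic. If fewer than $r$ members contained $f$, we could pick another edge in each of them and recolour $f$ with a colour that none of these edges has. Then no member would be monochromatic, a contradiction. Hence
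\[e(\Lambda)\leq|\mathscr L|\,e(\Lambda_0)/r\leq S\,e(\Lambda_0)/r<\varepsilon^3S/24.\]

A red-blue colouring $\chi$ of $\Lambda$ has a monochromatic slot in each member of $\mathscr L$. So for some colour, which we call $\val(\chi)$, at least $\varepsilon S$ slots are monochromatic in that colour. Let $U(\chi)$ be the set of their indices.

Let $\pi_1$ be the identity, and let $\pi_2,\pi_3$ be independent uniformly random permutations. Fix $\chi_1,\chi_2,\chi_3$. Reveal $\pi_2(j)$ and $\pi_3(j)$ for $\lceil\varepsilon S/2\rceil$ indices $j\in U(\chi_1)$, one index after another. Before each step, at least $\varepsilon S/2$ elements of each of $U(\chi_2)$ and $U(\chi_3)$ are still available. So the conditional probability that $\pi_2(j)\in U(\chi_2)$ and $\pi_3(j)\in U(\chi_3)$ is at least $\varepsilon^2/4$. The probability that this never happens is at most
\[(1-\varepsilon^2/4)^{\varepsilon S/2}\leq\exp(-\varepsilon^3S/8).\]
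There are $8^{e(\Lambda)}<\exp(\varepsilon^3S/8)$ triples of colourings. Hence some choice of $\pi_2,\pi_3$ works for all of them.
\end{proof}

\section{A Dichotomy for Arrowing}\label{sect:dich}
\subsection{The tractable case}
Suppose that $H$ is a star forest whose stars have $s_1\geq\dots\geq s_k\geq1$ edges. For $j,t\geq0$, let $H_{j,t}$ be the disjoint union of the stars $K_{1,s_i}$ with $i>j$ and $s_i>t$. If there are no such stars, then every graph contains $H_{j,t}$.

Let $G$ be an input graph. A \emph{certificate} consists of
\begin{itemize}
\item a set $Z$ of fewer than $k$ vertices and an integer $t$ with $0\leq t<n$,
\item a set $X$ of fewer than $n^2$ vertices outside $Z$, and
\item a set $F$ of fewer than $n^3$ edges of $G-Z$ that contains no copy of $H_{|Z|,t}$.
\end{itemize}
A spanning subgraph $R$ of $G$ \emph{obeys} the certificate if, in $R-Z$, every edge that meets $X$ belongs to $F$ and every vertex outside $X$ has degree at most $t$.

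\begin{lemma}\label{lem:cert}
A spanning subgraph $R$ of $G$ contains no copy of $H$ if and only if it obeys some certificate.
\end{lemma}
\begin{proof}
Suppose that $R$ obeys a certificate and contains $H$. At least $k-|Z|$ of the stars of this copy avoid $Z$, so $R-Z$ contains $H_{|Z|,t}$. The centres of its stars have degree greater than $t$, and thus lie in $X$. So all its edges belong to $F$, a contradiction.

Conversely, suppose that $R$ contains no copy of $H$. Let $Z$ be the set of vertices of degree at least $n$ in $R$. Stars with centres in $Z$ can be completed greedily. Hence $|Z|<k$, and $R-Z$ does not contain $H_{|Z|,0}$.

Let $t$ be the largest positive integer such that at least $n^2$ vertices have degree at least $t$ in $R-Z$, and let $t:=0$ if there is none. All degrees in $R-Z$ are smaller than $n$. So a set of fewer than $n$ vertices has fewer than $n^2$ vertices in its closed neighbourhood. Therefore stars with at most $t$ edges can be added greedily within $R-Z$, and $R-Z$ does not contain $H_{|Z|,t}$ either.

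Let $X$ be the set of vertices of degree greater than $t$ in $R-Z$, and let $F$ be the set of edges of $R-Z$ that meet $X$. This is a certificate, and $R$ obeys it.
\end{proof}

\begin{theorem}\label{thm:stars}
If $H$ is a star forest, then $\Arr(H)$ is in P.
\end{theorem}
\begin{proof}
There are polynomially many certificates. By Lemma~\ref{lem:cert} it suffices to test, for each pair of certificates, whether $G$ has a colouring whose red graph obeys the first and whose blue graph obeys the second.

Let $Z$ and $Z'$ be the first components of the two certificates. We may colour all edges that meet $Z$ red, and all other edges that meet $Z'$ blue, since neither certificate sees these edges. In the remaining graph, some edges are barred from being red or blue, and some vertices have upper bounds on their red or blue degree. If an edge is barred from both colours, the test fails. Otherwise we colour the edges whose colour is forced. It remains to find a spanning subgraph of the uncoloured edges in which every degree lies in a prescribed interval. This can be done in polynomial time by matching~\cite[Chapter~10]{LP}.
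\end{proof}

\subsection{The hard case: graphs with a cycle}
\begin{proof}[Proof of Theorem~\ref{thm:cycle}]
Take an instance of $\NAE$ as in Lemma~\ref{lem:nae}. For every variable $u$, take a copy $\Lambda_u$ of $\Lambda$. For every triple $(u_1,u_2,u_3)$ and every $j\leq S$, take a copy of $\Gamma$. Identify its terminal $J_i$ with a copy of $J_i$ in the slot $\sigma_{\pi_i(j)}$ of $\Lambda_{u_i}$. We use the $k$-th of the five copies if this is the $k$-th triple that contains $u_i$, so that no part of a slot is used twice. Call the resulting graph $G$. Since $\Gamma$ and $\Lambda$ only depend on $H$, the graph $G$ can be computed in polynomial time.

Suppose that the instance has a solution. Colour all edges of $\Lambda_u$ with the value of $u$, and give every copy of $\Gamma$ the standard colouring for the values of its triple. Consider a copy of $O$ in $G$.
\begin{itemize}
\item If it avoids all the graphs $\Lambda_u$, then it lies in one copy of $\Gamma$, which is tame by Lemma~\ref{lem:clause}(1).
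\item If it meets $\Lambda_u$, then it lies in the union of $\Lambda_u$ and the arms attached to it. Indeed, it is connected and has at most $n$ vertices, while the terminals of $\Gamma$ have distance at least $n$ from the class $0$. This union is a subgraph of $\hat\Lambda$ with a standard colouring, so it is tame by Lemma~\ref{lem:variable}(1).
\end{itemize}
In both cases the copy is not monochromatic, by Lemma~\ref{lem:tame}(1). Hence $G\not\to O$.

Suppose that the instance has no solution, and let $\chi$ be a colouring of $G$. Give each variable $u$ the value $\val(\chi|_{\Lambda_u})$. Some triple receives three equal values. By Lemma~\ref{lem:variable}(2), one of the copies of $\Gamma$ for this triple has all its terminals monochromatic in the same colour. By Lemma~\ref{lem:clause}(2) it contains a monochromatic copy of $H$. Hence $G\to H$.
\end{proof}

\subsection{The hard case: forests}
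Now let $H$ be a forest that is not a star forest. For a tree $T$ with at least one edge, let $a(T)$ be the size of the smaller side of its bipartition. If $T$ is not a star, then its non-leaves induce a tree $T^\circ$ with at least one edge, and we put $b(T):=a(T^\circ)$.

Let $B_0(s):=K_{s,n}$. We call the $s$ vertices on one side the \emph{hubs} and the $n$ others the \emph{rim}. Let $B_1(s)$ be obtained by attaching $n$ leaves to every rim vertex. Let $B_2(s)$ be obtained from $B_1(s)$ by attaching $n$ further leaves to each of the vertices just added. The use of unbalanced complete bipartite graphs to control monochromatic trees follows Szab\'o, Zumstein, and Z\"urcher~\cite{SZZ}.

\begin{lemma}\label{lem:trees}
Let $T$ be a tree with at most $n$ vertices that is not a star.
\begin{enumerate}
\item $1\leq b(T)\leq a(T)-1$.
\item $T$ embeds into each of $B_0(a(T))$, $B_1(b(T))$, and $B_2(b(T)-1)$.
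\item $T$ does not embed into $K_{s,m}$ if $s<a(T)$. If $s<b(T)$, it does not embed into any graph obtained from $K_{s,m}$ by attaching leaves.
\end{enumerate}
\end{lemma}
\begin{proof}
If $A$ and $A'$ are the sides of a tree with at least one edge, then $A'$ contains at most $|A|-1$ non-leaves. To see this, root the tree in $A$ and send each non-leaf in $A'$ to one of its children. Applied to $T$, this proves (1).

The first embedding in (2) is clear. For the second, choose a side of $T$ with exactly $b(T)$ non-leaves. Send these to the hubs, the other side to the rim, and the remaining leaves to the attached leaves.

For the third, apply the initial observation to $T^\circ$. It gives a side $A'$ of $T$ that contains at most $b(T)-1$ non-leaves of $T^\circ$. Send these to the hubs. Every other vertex $w\in A'$ has exactly one neighbour $w'$ that is not a leaf of $T$. Send $w'$ to the rim, $w$ to a vertex attached to the image of $w'$, and the other neighbours of $w$ to leaves attached to the image of $w$. All remaining vertices go to the rim.

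Finally, (3) holds because a connected graph has only one bipartition, and because no vertex of $T^\circ$ can be sent to a leaf.
\end{proof}

Let $a\geq2$ be the maximum of $a(T')$ over the components $T'$ of $H$. Call a component $T'$ \emph{critical} if $a(T')=a$. Let $b$ be the maximum of $b(T')$ over the critical components, and fix a critical component $T$ with $b(T)=b$. If $a=2$, then all critical components $T'$ have $b(T')=1$; in this case we choose $T$ to contain a path on five vertices, if possible.

A colouring is \emph{admissible} if neither colour contains a copy of every critical component. By Lemma~\ref{lem:trees}(2), an admissible colouring has no monochromatic copy of
\begin{equation}\label{eq:forbidden}
B_0(a),\qquad B_1(b),\qquad\text{or}\qquad B_2(b-1).
\end{equation}
Put $D:=v(B_2(a))$ and $N:=4^aD$. A vertex is \emph{$c$-high} if it is incident with at least $D$ edges of colour $c$.

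A \emph{variable gadget} consists of a set $W$ of $a+b-2$ vertices, a set $X$ of $2^{a+b}n$ vertices, all edges between $W$ and $X$, and at least $2n$ pendant vertices at each $x\in X$. We call the latter the \emph{children} of $x$.

\begin{lemma}\label{lem:clean}
Consider an admissible colouring of a graph that contains a variable gadget. Then there are a vertex $x\in X$ and a colour $c$ such that fewer than $2n$ children of $x$ are $c$-high.
\end{lemma}
\begin{proof}
By the pigeonhole principle there are a colour $c$, a partition $W=W_c\cup W_{\bar c}$, and a set $X'\subseteq X$ of size $2n$ with the following property. Every $x\in X'$ is joined to $W_c$ in colour $c$, to $W_{\bar c}$ in colour $\bar c$, and to at least $n$ of its children in colour $c$. By~\eqref{eq:forbidden} we have $|W_{\bar c}|\leq a-1$ and $|W_c|\leq b-1$, so equality holds in both.

Since $a-1\geq b$ and there is no monochromatic $B_1(b)$, fewer than $n$ vertices of $X'$ are joined to $n$ of their children in colour $\bar c$. Moreover, fewer than $n$ vertices of $X'$ are joined in colour $c$ to $n$ children that are $c$-high. Otherwise we could greedily choose leaves for these children and obtain a copy of $B_2(b-1)$ in colour $c$. Any $x\in X'$ of neither kind is as required.
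\end{proof}

In the situation of Lemma~\ref{lem:clean}, we choose such $x$ and $c$. We call $x$ the \emph{selected vertex} and $\bar c$ the \emph{value} of the gadget. A child of $x$ is \emph{clean} if it is not $c$-high. Thus all but fewer than $D$ edges at a clean child have the value as their colour.

\begin{proposition}\label{prop:forest}
Given an instance of $\NAE$, one can compute in polynomial time a graph $G$ with the following properties. If the instance is satisfiable, then $G\not\to T$. If $G$ has an admissible colouring, then the instance is satisfiable.
\end{proposition}
\begin{proof}
We assume that the variables in each triple are distinct.

\smallskip\noindent\emph{Constraint gadgets.}
A constraint gadget is a graph with some distinguished vertices, its \emph{inputs}, each of which belongs to one of at most three variables. The inputs will be identified with children in the gadgets of these variables. We need two properties.
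\begin{enumerate}
\item[(S)] In an admissible colouring in which all inputs are clean, the values of the variables satisfy the constraint.
\item[(C)] For all values that satisfy the constraint, the gadget has a colouring without a monochromatic $T$ in which every edge at an input has the value of the variable of that input.
\end{enumerate}

The \emph{basic gadget} is $K_{a,N}$, with the $a$ vertices of the first side as inputs. Its constraint is that the inputs do not all have the same value. Property (S) holds since $N-aD\geq n$ and there is no monochromatic $B_0(a)$. Property (C) holds by Lemma~\ref{lem:trees}(3).

If $a\geq3$, we represent a triple $(u,v,w)$ by the basic gadget with $a-2$ inputs from $u$, one from $v$, and one from $w$.

Now suppose that $a=2$. Every critical component then consists of two vertices with a common neighbour and some leaves attached to them. For each variable $v$ we add a variable $v'$, and we use the basic gadget for the constraint $v\neq v'$. A triple $(u,v,w)$ is then equivalent to the constraint that $u=v'$ or $w=v'$.

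A \emph{probe} for a pair of variables has one input from each of them and a \emph{centre} $o$. Each input is joined to $o$ by $N$ paths of length two, with distinct middle vertices. Suppose that an input is clean and has value $c$ in an admissible colouring. Then fewer than $D$ of its paths start with the colour $\bar c$. Fewer than $n$ of them are entirely of colour $c$, as there is no monochromatic $B_0(2)$. So $o$ is $\bar c$-high. Hence, if the two inputs are clean and have different values, then $o$ is high in both colours.

Conversely, given values, colour the first edge of each path with the value of its input and the second edge with the other colour. Then all monochromatic components of the probe are stars. If both values equal $c$, then no edge at $o$ has colour $c$. We distinguish two cases.
\begin{itemize}
\item Suppose that $T$ contains no path on five vertices. Then every critical component is a star with one edge subdivided. Take probes for $(u,v')$ and $(w,v')$, and join their centres by an edge. If both centres are high in both colours, then the colour of this edge contains every critical component. This proves (S). For (C), one centre has no edge of some colour $c$. Give the new edge this colour; all monochromatic components are still stars.
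\item Suppose that $T$ contains a path on five vertices. Take one probe for $(u,v')$ and two probes for $(w,v')$, and join the three centres to a new vertex. Two of the new edges have the same colour. If all centres are high in both colours, then this colour contains every critical component. This proves (S). For (C), one centre has no edge of some colour $c$. Give the colour $c$ to the new edge at this centre and to one other new edge, and give the colour $\bar c$ to the third. There is no monochromatic path on five vertices.
\end{itemize}

\smallskip\noindent\emph{The graph $G$.}
Take one variable gadget for each variable. For each constraint, and each choice of one vertex $x\in X$ in the gadget of each of its variables, add $6n$ copies of the constraint gadget. Their inputs are new children of the chosen vertices, and no child is used twice. Finally, give every $x\in X$ another $2n$ children. As $|X|$ only depends on $H$, this takes polynomial time.

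Suppose that $G$ has an admissible colouring. Select vertices and values by Lemma~\ref{lem:clean}. For each constraint, consider the $6n$ copies that belong to the selected vertices. Fewer than $6n$ of them have an input that is not clean. By (S), the values satisfy the constraint.

Suppose that the instance is satisfiable, and colour the constraint gadgets according to (C). In the gadget of a variable with value $c$, colour the edges between $X$ and $a-1$ vertices of $W$ with $c$, and all other edges with $\bar c$. Every input then has only edges of colour $\bar c$ in its variable gadget, and only edges of colour $c$ in its constraint gadget. So every monochromatic component lies in a single gadget. In a variable gadget, the two colour classes are $K_{a-1,|X|}$ and $K_{b-1,|X|}$ with leaves attached. By Lemma~\ref{lem:trees}(3), neither contains $T$.
\end{proof}

\begin{theorem}\label{thm:forest}
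If $H$ is a forest but not a star forest, then $\Arr(H)$ is coNP-hard.
\end{theorem}
\begin{proof}
Let $G$ be as in Proposition~\ref{prop:forest}. Let $G_1$ be the disjoint union of $G$ and $K_{2a-2,N}$, and let $G_2$ consist of $2n$ disjoint copies of $G_1$. The graph $K_{2a-2,N}$ splits into two copies of $K_{a-1,N}$. So if the instance is satisfiable, then $G_2\not\to T$ and hence $G_2\not\to H$.

Suppose that the instance is unsatisfiable. We claim that in every colouring of $G_1$, one colour contains each component of $H$. Some $n$ vertices on the large side of $K_{2a-2,N}$ send the same pattern of colours to the small side. If this yields a monochromatic $K_{a,n}$, the claim holds. Otherwise both colours contain $K_{a-1,n}$,and hence every non-critical component. The colouring of $G$ is not admissible, so one colour also contains every critical component. This proves the claim.

In any colouring of $G_2$, the claim holds with the same colour in $n$ of the copies of $G_1$. Taking the components of $H$ from different copies, we obtain a monochromatic copy of $H$. Hence $G_2\to H$.
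\end{proof}

\subsection{The dichotomy: conclusion}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Star forests are covered by Theorem~\ref{thm:stars}, and all other forests by Theorem~\ref{thm:forest}. If $H$ contains a cycle, then $\Arr(H)$ is coNP-hard by Theorem~\ref{thm:cycle}, because $G\not\to O$ implies $G\not\to H$. In all cases the problem is in coNP.
\end{proof}

\section{Conclusion and Open Problems}
Unless P equals NP, the problem $\Arr(H)$ is tractable exactly if $H$ contains neither a cycle nor a path with three edges. For graphs with a cycle, the hardness comes from a Boolean constraint on canonical colourings, and it does not depend on how $H$ is assembled around its indecomposable subgraphs. Two natural extensions are not settled by our results.
\begin{enumerate}
\item What is the complexity of the off-diagonal problem for an arbitrary pair $(H_1,H_2)$? Theorem~\ref{thm:cycle} gives hardness whenever $O\subseteq H_1\subseteq H$ and $O\subseteq H_2\subseteq H$, for some graph $H$ with a cycle and its subgraph $O$. Our gadgets use the symmetry between the two colours, and the full classification has further tractable cases~\cite{HHR,Hassan}.
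\item What is the classification for three or more colours? Here the border is different, since already the path with two edges gives the problem of proper edge-colouring.
\end{enumerate}

\end{document}
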